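\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ma}{\mathbf}
\newcommand{\ve}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{pro}{Proposition}
\theoremstyle{definition}
\newtheorem*{notat}{Notation}

\begin{document}
\title{Arbitrary sieves in short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be a product of many primes of comparable logarithmic size, and retain an arbitrary set of residue classes, of density at least $\delta$, modulo each of them. For almost all such $q$ we show that, however the classes are chosen, every interval of length $q^\ve$ contains the expected number of surviving integers.
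\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\cP$ be a set of $k$ primes, with product $q$. Suppose that for each $p\in\cP$ we are given a set of residue classes $A_p\subseteq\F_p$, of density $\delta_p=\#A_p/p$. For an interval $I$ consisting of $N$ integers, put
$$
Z(I):=\#\{n\in I: n \bmod p\in A_p \text{ for all } p\in\cP\}.
$$
If $q\mid N$ then $Z(I)=N\prod\delta_p$, by the Chinese remainder theorem. This paper asks how small $N$ can be if one is still to have
\begin{equation}\label{eq:goal}
Z(I)=(1+o(1))N\prod_{p\in\cP}\delta_p
\end{equation}
for every $I$, when nothing is known about the sets except that $\delta_p\ge\delta$.

The number of primes certainly has to be large. To see this, choose integers $a_p$ with $\sum a_p/p\equiv 1/q \bmod 1$, and let $A_p=\{x:\|a_px/p\|\le\delta/2\}$, a set of density about $\delta$. Every surviving integer then has $\|n/q\|\le k\delta/2$, so that there is a gap of length $\gg q$ if $k<1/\delta$.

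When a positive proportion of the classes is removed, the large sieve supplies upper bounds for $Z(I)$, but no lower bounds. Granville and Kurlberg \cite{GK} have found the spacing statistics of the sifted set, which govern typical intervals, on the assumption that the $A_p$ have the correlations of random sets. Arbitrary sets, which may be far sparser than ours, are treated by Kowalski and Soundararajan \cite{KS}. They prove equidistribution on average over $q$, with a logarithmic saving in the discrepancy, and this concerns intervals of length $q^{1-o(1)}$. One can do much better for sets of algebraic origin, such as the quadratic residues. Here the $q$-analogue of van der Corput's method, developed by Heath-Brown \cite{HB} and by Graham and Ringrose \cite{GR}, reaches intervals of length $q^\ve$. It rests on Weil's estimates, which have no counterpart for a general set.

For polynomials in place of integers the question is essentially the local leakage problem of Benhamouda, Degwekar, Ishai and Rabin \cite{BDIR}. The Fourier-analytic method introduced there works in a range corresponding to $N\ge q^{\theta}$ with $\theta>1/2$, even in the version for random codes due to Maji, Paskin-Cherniavsky, Suad and Wang \cite{MPSW}. Over $\Z$ we know of no earlier result, for any family of moduli, which gives so much as $Z(I)>0$ for all sets of density $1/2$ and all intervals of length $q^{1/2}$. We shall obtain the range $N\ge q^\ve$ for almost all moduli.

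\begin{thm}\label{main}
Let $\delta,\ve\in(0,1)$. There are constants $C,c>0$, depending only on $\delta$ and $\ve$, with the following property. Let $\cQ$ be any set of primes in an interval $[y,y^2]$, and let $C\le k\le\#\cQ$. Then, for all but a proportion $(Ck/\#\cQ)^{ck}$ of the $k$-element subsets $\cP\subseteq\cQ$, we have
\begin{equation}\label{eq:asym}
\Big|Z(I)-N\prod_{p\in\cP}\delta_p\Big|\le e^{-ck}N\prod_{p\in\cP}\delta_p
\end{equation}
for every choice of sets with $\delta_p\ge\delta$, and every interval with $N\ge q^\ve$.
\end{thm}

The exceptional moduli do not depend on the sets or on the interval. In particular, for the remaining $q$, no such sieve can leave a gap longer than $q^\ve+1$. The theorem has content for $k$ ranging from a large constant up to a positive proportion of $\#\cQ$. If $\#\cQ\ge y$ and $k\le y^{1/2}$, with $y$ large, the exceptional proportion is at most a negative power of $q$. An affine change of the $A_p$ shows that $I$ may be replaced by any arithmetic progression whose difference is coprime to $q$.

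We can also say exactly what is required of an individual modulus. For $\ma{a}=(a_p)\in\prod_p\F_p$ write
$$
\theta(\ma{a}):=\sum_p a_p/p\in\R/\Z.
$$
Given an integer $M\ge2$, we call $\cP$ \emph{$M$-regular} if
\begin{equation}\label{eq:reg}
\#\Big\{\ma{a}\in\prod_{p\in\cP}L_p:\|\theta(\ma{a})\|\le q^{-1/M}\Big\}\le e^{k/M}
\end{equation}
for all sets $L_p\subseteq\F_p$ with $\#L_p\le M$.

\begin{thm}\label{crit}
Let $\cP$ be a set of $k$ primes in $[y,y^2]$.
\begin{enumerate}
\item[(i)] Given $\delta,\ve\in(0,1)$ there exist $M$ and $c>0$ such that, if $k\ge M$ and $\cP$ is $M$-regular, then \eqref{eq:asym} holds whenever $\delta_p\ge\delta$ and $N\ge q^\ve$.
\item[(ii)] Given $M$ there exist $\delta,\ve,k_0>0$ such that, if $k\ge k_0$ and $Z(I)\le2N\prod\delta_p$ whenever $\delta_p\ge\delta$ and $N\ge q^\ve$, then $\cP$ is $M$-regular.
\end{enumerate}
\end{thm}

Thus the only possible obstruction to \eqref{eq:goal} is an abundance of linear relations. Equivalently, regularity bounds the size of a set of integers up to $q^{1-1/M}$ which occupies at most $M$ classes modulo each prime. Gallagher's larger sieve \cite{Gal} does this only for integers up to about $q^{1/M}$, and the same limit appears in the decoding of Chinese remainder codes \cite{GSS}. It is plausible that every $\cP$ is $M$-regular once $k$ is large. We have not proved this, and so we do not obtain \eqref{eq:goal} for a prescribed modulus, such as the product of all the primes in $[y,y^2]$.

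\begin{notat}
We write $e(x)=e^{2\pi ix}$ and $e_p(x)=e(x/p)$, and $\|x\|$ is the distance from $x$ to $\Z$. Vectors are measured in the maximum norm. For a set $S$ of primes, $q_S$ is the product of its elements. A function is \emph{$1$-bounded} if it takes values in the complex unit disc, and $\Delta_tf(x):=f(x+t)\overline{f(x)}$. Averages are denoted by $\E$, and Shannon entropy, to base $e$, by $\HH$.
\end{notat}

\section{Overview of the proof}

Theorem \ref{main} follows from Theorem \ref{crit}(i), once we know that almost all sets of primes are regular. This is shown in \S\ref{s:reg} by the geometry of numbers. The point is that, in an irregular set, a positive proportion of the primes are almost determined by the others.

For Theorem \ref{crit}(i) we study averages of $\prod_pf_p(n)$ over $n\le N$, where $f_p$ has period $p$. The main term in \eqref{eq:goal} is exponentially small in $k$ compared with $N$. Hence an error can be neglected only if it is at most $e^{-\lambda k}$, with $\lambda$ at our disposal. We will show that the average is as small as this unless nearly every $f_p$ correlates with a polynomial phase $e_p(P(x))$ of bounded degree.

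A van der Corput shift by multiples of $q_B$ removes the primes in a set $B$, and replaces each remaining $f_p$ by a derivative $\Delta_tf_p$. If one repeats this until the sum is complete, one learns only that the $f_p$ have large Gowers norms, which is too weak. We therefore difference once, and describe the resulting sums by induction. For many $t$ we find polynomials $P_p$, correlating with the $\Delta_tf_p$, such that $\sum P_p/p$ lies on a major arc.

The pairs $(t,P_p)$ belong to a small nilpotent group. Regularity prevents the products of these pairs from growing, and this forces them to cluster on a coset of a subgroup. The relevant subgroups come from differencing a single polynomial, which is then seen to correlate with $f_p$.

The facts needed at a single prime are collected in \S\ref{s:prelim}, and the induction occupies \S\S\ref{s:main} and \ref{s:vdc}. Its outcome is an upper bound that loses a factor $e^{o(k)}$. In \S\ref{s:end} we turn this into an asymptotic formula, by means of Cauchy's inequality for the coefficients of a polynomial.

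\section{Preliminary results}\label{s:prelim}

We shall use Weyl's inequality in the following standard form. It follows from \cite[Proposition 4.3]{GT}, on passing from binomial coefficients to monomials.

\begin{lem}\label{lem:weyl}
For each $s\ge1$ there is a constant $A$ such that, if $0<\sigma<1/2$ and
$$
\Big|\sum_{0\le m<L}e(\gamma_1m+\cdots+\gamma_sm^s)\Big|\ge\sigma L,
$$
then some positive integer $r\le\sigma^{-A}$ satisfies $\|r\gamma_j\|\le\sigma^{-A}L^{-j}$ for $1\le j\le s$.
\end{lem}

In the next two lemmas $s\ge1$ and $\eta,\xi\in(0,1)$ are fixed. The implied constants may depend on them, and $p$ is sufficiently large in terms of them. Let $\cV$ be the space of polynomials over $\F_p$ of degree at most $s$ with no constant term. For $f:\F_p\to\mathbb{C}$ and $P\in\cV$ put
$$
\widehat f(P):=\E_xf(x)e_p(-P(x)),\qquad \|f\|_s:=\max_{P\in\cV}|\widehat f(P)|.
$$
Weil's bound states that
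\begin{equation}\label{eq:weil}
|\E_xe_p(P(x))|\le sp^{-1/2}\qquad(0\ne P\in\cV).
\end{equation}
If $f$ is $1$-bounded and $|\widehat f(P)|\ge\eta$ for $J$ polynomials $P$, then Cauchy's inequality gives $(J\eta)^2\le J+J^2sp^{-1/2}$. Thus
\begin{equation}\label{eq:few}
\#\{P\in\cV:|\widehat f(P)|\ge\eta\}\le2\eta^{-2}.
\end{equation}
The following decomposition is obtained by the boosting argument of Trevisan, Tulsiani and Vadhan \cite{TTV}.

\begin{lem}\label{lem:dec}
Any $1$-bounded $f$ can be written as $f^\sharp+f^\flat$, where $|f^\sharp|\le2$, $\|f^\flat\|_s\le\eta$ and
$$
f^\sharp=\sum_{P\in L}c_Pe_p(P),\qquad |c_P|\le|\widehat f(P)|+\eta,
$$
for a set $L\subseteq\cV$ with $O(1)$ elements.
\end{lem}

\begin{proof}
Put $\eta'=\eta/3$, let $\Pi$ be the nearest-point projection onto the unit disc, and start with $g_0=0$. If $\|f-g_i\|_s>\eta'$, choose a unimodular multiple $\chi_i$ of some $e_p(P)$ such that $\E(f-g_i)\overline{\chi_i}>\eta'$, and set $g_{i+1}=\Pi(g_i+\eta'\chi_i)$. Since $\Pi$ is a contraction that fixes the values of $f$, we have
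$$
\E|f-g_{i+1}|^2\le\E|f-g_i|^2-\eta'^2.
$$
The process therefore stops with $i\le\eta'^{-2}$.

The final $g_i$ is a continuous function of $\chi_0,\dots,\chi_{i-1}$, and this function depends only on $i$ and $\eta$. Approximate it uniformly, to within $\eta'$, by a trigonometric polynomial. This produces $f^\sharp=\sum_{P\in L}c_Pe_p(P)$ with $\#L\ll1$, $c_P\ll1$, $|f^\sharp|\le2$ and $\|f-f^\sharp\|_s\le2\eta'$. By \eqref{eq:weil} we have $c_P=\widehat{f^\sharp}(P)+O(p^{-1/2})$, and the lemma follows.
\end{proof}

We make $G_p:=\F_p\times\cV$ into a group of order $p^{s+1}$ by the rule
\begin{equation}\label{eq:law}
(t,P)(t',P')=\big(t+t',\,P(x)+P'(x+t)-P'(t)\big).
\end{equation}
The unitary operators $\rho(t,P)f(x):=e_p(-P(x))f(x+t)$ multiply according to the same rule, up to scalars of modulus $1$. Writing $\langle f,g\rangle=\E f\overline g$, we define
$$
\Gamma(f,\eta):=\{g\in G_p:|\langle\rho(g)f,f\rangle|\ge\eta\}
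=\{(t,P):|\widehat{\Delta_tf}(P)|\ge\eta\}.
$$
For $1$-bounded $f$ this set has $O(1)$ elements with a given first coordinate, by \eqref{eq:few}. Our analysis of it adapts an argument of Gowers \cite{Gow} for $s=1$.

\begin{lem}\label{lem:cover}
Let $f$ be $1$-bounded. Apart from at most $\xi p$ elements, $\Gamma(f,\eta)$ is covered by $O(1)$ sets $xW$, with $x\in G_p$ and $W=W^{-1}\subseteq G_p$, such that the following hold for each $m\ge1$.
\begin{enumerate}
\item[(i)] The product set $W^m$ has $O_m(1)$ elements with a given first coordinate.
\item[(ii)] If $W^m$ contains a non-trivial subgroup, then $\|f\|_{s+1}\gg_m1$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\Gamma=\Gamma(f,\eta)$, and let $X\subseteq\Gamma$ have more than $\xi p$ elements. For suitable unimodular $c_g$ we have $\langle\sum_{g\in X}c_g\rho(g)f,f\rangle\ge\eta\#X$, whence
$$
\sum_{g_1,g_2\in X}|\langle\rho(g_1^{-1}g_2)f,f\rangle|\ge\eta^2(\#X)^2.
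$$
Thus $g_1^{-1}g_2$ lies in $\Gamma(f,\eta^2/2)$, a set of size $O(p)$, for $\gg p^2$ pairs. It follows that $g_1^{-1}g_2=g_3^{-1}g_4$ has $\gg(\#X)^3$ solutions in $X$. Under this hypothesis, Tao's non-commutative Balog--Szemer\'edi--Gowers theorem \cite[Theorem 5.4]{Tao} provides an $O(1)$-approximate group $W$, with $\#W\ll\#X$, and an element $x$ with $\#(X\cap xW)\gg\#X$. In particular $W=W^{-1}$ and
$$
\#W^m\ll_mp,\qquad \#(\Gamma\cap xW)\gg p.
$$
We obtain the covering by starting with $X=\Gamma$, removing $xW$, and repeating.

The set $W$ contains $\gg p$ elements with distinct first coordinates. Their products with the elements of $W^m$ having a given first coordinate are distinct members of $W^{m+1}$. This proves (i).

For (ii) we may take a subgroup $K\subseteq W^m$ of order $p$. Since $\#(WK)\ll_mp$, the set $xW$ meets $O_m(1)$ left cosets of $K$. Hence $\#(\Gamma\cap x'K)\gg_mp$ for some $x'$. We may assume that $p$ is large in terms of $m$, since $\|f\|_1\ge(\eta/p)^{1/2}$ whenever $\Gamma$ is non-empty. The first coordinate is then non-constant on $K$, so that $K$ is generated by an element $(1,P)$.

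Choose $Q$ of degree at most $s+1$ with $Q(x+1)-Q(x)=P(x)$. Up to constant terms, $K$ consists of the pairs $(t,Q(x+t)-Q(x))$. Put $F=e_p(-Q)f$ and $F'=e_p(-Q)\rho(x')^{-1}f$. Then Parseval's identity gives
$$
1\ll_m\E_t|\langle F(\cdot+t),F'\rangle|^2\le\|F\|_1^2\,\E|F'|^2\le\|f\|_{s+1}^2,
$$
as required.
\end{proof}

Our last lemma is an entropy version of a familiar principle, that almost no growth implies closeness to a subgroup. See Fournier \cite{Fou} and Tao \cite{Tao2} for related statements.

\begin{lem}\label{lem:ent}
Let $U,V$ be independent random elements of a finite group, with
$$
2\HH(UV)-\HH(U)-\HH(V)\le10^{-6}.
$$
Suppose that $U$ takes no value with probability $9/10$ or more, and let $\Sigma$ be its support. Then $\Sigma^{-1}\Sigma$ contains a non-trivial subgroup.
\end{lem}

\begin{proof}
Let $\mu,\nu,\omega$ be the laws of $U,V,UV$, and write $|\cdot|$ for the $\ell^1$-norm. The differences $\HH(UV)-\HH(U)$ and $\HH(UV)-\HH(V)$ are the mean relative entropies, with respect to $\omega$, of the translates $\mu V$ and $U\nu$. Pinsker's inequality therefore gives
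$$
\E|\mu V-\omega|\le\alpha,\qquad\E|U\nu-\omega|\le\alpha,
$$
with $\alpha=1/500$. Choose $u_0,v_0$ with $|\mu v_0-\omega|\le\alpha$ and $|u_0\nu-\omega|\le\alpha$.

The function $d(g)=|\mu g-\mu|$ satisfies $d(g^{-1})=d(g)\le2$ and $d(gg')\le d(g)+d(g')$. We have $\E d(Vv_0^{-1})\le2\alpha$, and the laws of $Vv_0^{-1}$ and $u_0^{-1}U$ differ by at most $2\alpha$. Hence $\E d(u_0^{-1}U)\le6\alpha$. The set $\Sigma_0=\{u\in\Sigma:d(u_0^{-1}u)\le1/8\}$ therefore has $\mu(\Sigma_0)\ge1-48\alpha>9/10$.

Let $K=\{g:d(g)\le1/2\}$. If $g\in K$ then $\mu(\Sigma_0g^{-1})\ge2/5$, so that $\Sigma_0g^{-1}$ meets $\Sigma_0$. Thus $g\in\Sigma_0^{-1}\Sigma_0$, and so $d(g)\le1/4$. It follows that $K$ is a subgroup contained in $\Sigma^{-1}\Sigma$. It contains $u_0^{-1}\Sigma_0$, which has at least two elements.
\end{proof}

\section{Regular sets of primes}\label{s:reg}

The following result reduces Theorem \ref{main} to Theorem \ref{crit}(i). It plays the part that is taken in coding theory by results on Reed--Solomon codes with random evaluation points, such as \cite{BGM}.

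\begin{pro}\label{pro:reg}
For each $M\ge2$ there exist $C,c>0$ such that, if $\cQ$ is a set of primes in $[y,y^2]$ and $C\le k\le\#\cQ$, then all but a proportion $(Ck/\#\cQ)^{ck}$ of the $k$-element subsets of $\cQ$ are $M$-regular.
\end{pro}

\begin{proof}
All constants may depend on $M$, and we may assume that $k$ is large and $\#\cQ\ge Ck$. Put
$$
v=2M^2,\qquad r=M^v+1,\qquad\beta=\frac{1}{2Mv},\qquad j=\lfloor\beta k/2\rfloor.
$$
Suppose that \eqref{eq:reg} fails for $\cP$. Each vector counted there has $\theta(\ma{a})=m/q$ for an integer $m$ with $|m|\le q^{1-1/M}$ and $m\equiv a_pq/p \bmod p$. We therefore obtain a vector $\ma{m}\in\Z^r$ with distinct coordinates and $|\ma{m}|\le q^{1-1/M}$, whose coordinates occupy at most $M$ classes modulo each $p\in\cP$.

By a \emph{pattern} we shall mean a partition of $\{1,\dots,r\}$ into at most $M$ parts. Let $\pi_p$ be the pattern formed by the coordinates of $\ma{m}$ modulo $p$. For $S\subseteq\cP$, let $\mathsf{L}_S$ be the lattice of $\ma{u}\in\Z^r$ which are constant modulo $p$ on each part of $\pi_p$, for every $p\in S$. Write $V_S(T)\subseteq\Q^r$ for the span of the vectors in $\mathsf{L}_S$ with $|\ma{u}|\le T$.

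The lattice $\mathsf{L}_\cP$ contains $q\Z^r$ and has determinant at least $q^{r-M}$. Suppose that $V_\cP(T)$ has dimension $w$. On completing $w$ independent short vectors by multiples of coordinate vectors, we see that
$$
q^{r-M}\le r!\,T^wq^{r-w}.
$$
Hence $w\le v$ if $T\le q^{1-1/(2M)}$. Now put $T_i=q^{1-1/M+i\beta}$ for $0\le i\le v$. The spaces $V_\cP(T_i)$ increase with $i$, contain $\ma{m}$, and have dimension at most $v$. Thus
$$
V:=V_\cP(T_i)=V_\cP(T_{i+1})
$$
for some $i$. If $B\subseteq\cP$ has $j$ elements then $q_B\le q^\beta$. Moreover $q_B\mathsf{L}_{\cP\setminus B}\subseteq\mathsf{L}_\cP\subseteq\mathsf{L}_{\cP\setminus B}$, and it follows that
\begin{equation}\label{eq:stable}
V=V_{\cP\setminus B}(T_i).
\end{equation}

We next show that $V$ detects many of the primes in $\cP$. The lattice $V\cap\Z^r$ has a basis of vectors of size $O(y^{2k})$, and we fix one such basis for each $V$. For a pattern $\pi$, let $V^\pi$ be the space of vectors in $V$ that are constant on each part of $\pi$. In terms of the basis, $V^\pi$ is the kernel of an integer matrix whose rows represent differences of coordinates. Take a non-zero minor of this matrix of the largest possible order, or $1$ if the matrix vanishes. Let $D(V)$ be the product of these minors over all patterns. Then $0<|D(V)|\le y^{O(k)}$, so that $D(V)$ has $O(k)$ prime factors in $\cQ$.

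If $p\nmid D(V)$, each matrix keeps its rank modulo $p$. Its kernel modulo $p$ is then the reduction of its integer kernel. Thus, for $p\in\cP$ with $p\nmid D(V)$, the vector $\ma{m}$ is congruent modulo $p$ to an integer vector in $V'=\sum_\pi V^\pi$.

The space $V'$ is spanned by at most $v$ vectors, each having at most $M$ distinct coordinates. As $r>M^v$, there are indices $a\ne b$ such that $u_a=u_b$ throughout $V'$. Hence every $p\in\cP$ divides $D(V)(m_a-m_b)$. But $0<|m_a-m_b|\le2q^{1-1/M}$. The primes of $\cP$ dividing $D(V)$ therefore have product at least $q^{1/M}/2$, and so there are at least $k/(2M)-1\ge j$ of them. Let $B$ consist of $j$ such primes.

We can now count the irregular sets. Given $\cP\setminus B$, there are at most $M^{rk}$ choices for its patterns. By \eqref{eq:stable} there are then at most $r$ choices for $V$, and after this there are $2^{O(k)}$ choices for $B$. The proportion of irregular sets is thus at most
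$$
e^{O(k)}\binom{\#\cQ}{k-j}\binom{\#\cQ}{k}^{-1}\le e^{O(k)}\Big(\frac{2k}{\#\cQ}\Big)^j.
$$
Since $j\gg k$, this proves the proposition.
\end{proof}

We end this section by proving Theorem \ref{crit}(ii). Choose an integer $J\ge5$ with $\cos(2\pi/J)\ge e^{-1/(4M)}$, and take $\delta=J^{-M}$, $\ve=1/(2M)$ and $N=\lceil q^\ve\rceil$. Given the sets $L_p$, let
$$
A_p=\{x\in\F_p:\|ax/p\|\le1/J\text{ for all }a\in L_p\}.
$$
Then $\delta_p\ge\delta$ by the pigeonhole principle, and $|\E_x1_{A_p}(x)e_p(-ax)|\ge e^{-1/(4M)}\delta_p$ for $a\in L_p$. Suppose that $\ma{a}$ is counted in \eqref{eq:reg} and that $k$ is large. The function $u\mapsto Z((u,u+N])$ on $\Z/q\Z$ then has a Fourier coefficient at $\theta(\ma{a})$ of modulus at least $\frac12e^{-k/(4M)}N\prod\delta_p$. By Parseval's identity there are at most $16e^{k/(2M)}\le e^{k/M}$ such vectors.

\section{Products of periodic functions: the main estimate}\label{s:main}

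We turn to Theorem \ref{crit}(i). Fix $\delta$ and $\ve$, and put
\begin{equation}\label{eq:c}
\kappa=\frac{\sin\pi\delta}{\pi\delta}<1,\qquad R=\kappa^{-1/2},\qquad c=\frac{\ve}{10}\log R.
\end{equation}
If no $M$ were admissible with this $c$, there would be a sequence of counterexamples to \eqref{eq:asym} in which $\cP$ is $M$-regular, with $k\ge M\to\infty$. We work along such a sequence for the rest of the paper. After translating the $A_p$ we may suppose that $I=[1,N]$.

A quantity is \emph{fixed} if it is constant along the sequence. Implied constants, and the rate of decay in $o(\cdot)$, may depend on fixed quantities. Our assertions are made for all sufficiently late terms, uniformly in the subsets of $\cP$, the functions and the sets $L_p$ that they involve. We have $y\ge k^{1/2}\to\infty$ and $N\ge y^{\ve k}$. Thus any fixed positive power of $N$ eventually exceeds any quantity $e^{O(k)}$.

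We begin by extending \eqref{eq:reg} from the neighbourhood of $0$ to all the major arcs.

\begin{lem}\label{lem:major}
Fix $M,\lambda,\alpha>0$. Let $\cR\subseteq\cP$, and let $L_p\subseteq\F_p$ have at most $M$ elements for $p\in\cR$. Then there are at most $e^{o(k)}$ vectors $\ma{a}\in\prod_{p\in\cR}L_p$ such that $\|r\theta(\ma{a})\|\le y^{-\alpha k}$ for some positive integer $r\le e^{\lambda k}$.
\end{lem}

\begin{proof}
Suppose first that $r$ is given. It has $o(k)$ prime factors in $\cP$, and so the map $\ma{a}\mapsto r\ma{a}$ has fibres of size at most $e^{o(k)}$. Since $y^{-\alpha k}\le q^{-\alpha/2}$, the result for this $r$ follows from \eqref{eq:reg}. Here we use the sets $rL_p$ for $p\in\cR$, and $\{0\}$ for the other primes.

Now let $\mathcal{A}$ be the set of all the vectors in question, which we may take to be non-empty. Let $X_1,X_2,\dots$ be independent and uniform on $\mathcal{A}$, and put $U_m=X_1+\cdots+X_m$. For fixed $m$, the point $\theta(U_m)$ is within $my^{-\alpha k}$ of an element of $\Q/\Z$ of order at most $e^{m\lambda k}$. This element is unique, and it is the sum of the elements attached to the $X_i$. Denote its order by $r(U_m)$, and define $r(X_i)$ similarly.

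Let $m\ge2$ and $g=\gcd(r(U_{m-1}),r(X_m))$. An integer of size $e^{O(k)}$ has at most $e^{o(k)}$ divisors. By the independence of $U_{m-1}$ and $X_m$ we therefore have
$$
\HH(g)\le\HH(g\mid U_{m-1})+\HH(g\mid X_m)=o(k).
$$
Furthermore $r(X_m)$ divides $g\,r(U_m)$, as one checks prime by prime. Given $g$ and $U_m$, there are consequently at most $e^{o(k)}$ possibilities for $r(X_m)$. By the first paragraph the same is then true of $X_m$, and so of $U_{m-1}$. Hence
$$
\HH(U_{m-1})+\HH(X_m)\le\HH(U_m)+o(k).
$$
Each coordinate of $U_m$ takes at most $(m+1)^M$ values, so that
$$
m\log\#\mathcal{A}\le\HH(U_m)+o(k)\le kM\log(m+1)+o(k).
$$
Since $m$ is arbitrary, the lemma follows.
\end{proof}

For $\cR\subseteq\cP$ and a family $f=(f_p)$ of functions on the fields $\F_p$, we write
$$
\Lambda_\cR(f):=\frac1N\sum_{n\le N}\prod_{p\in\cR}f_p(n).
$$
Set $b=\lfloor\ve k/8\rfloor$, so that any $b$ primes in $\cP$ have product at most $N^{1/4}$. Our main estimate is as follows.

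\begin{pro}\label{pro:inv}
Fix an integer $s\ge1$ and $\tau,\lambda>0$. Then there is a fixed $\eta>0$ with the following property. Suppose that $\#\cR\le sb$, that the $f_p$ are $1$-bounded, and that $\|f_p\|_s\le\eta$ for more than $\tau k$ primes $p\in\cR$. Then $|\Lambda_\cR(f)|\le e^{-\lambda k}$.
\end{pro}

This will be proved in \S\ref{s:vdc} by induction on $s$. Both for the induction and for the application we need the consequence below. Given a family $\ma{P}=(P_p)$ of polynomials, we write $\theta_j(\ma{P})$ for $\theta(\ma{a})$, where $a_p$ is the coefficient of $x^j$ in $P_p$.

\begin{lem}\label{lem:struct}
Assume Proposition \ref{pro:inv} for a given $s$. Fix $\lambda>0$, $\eta\in(0,1)$ and $0<\tau\le\ve/(16s)$. Suppose that $\#\cR\le sb$, that the $f_p$ are $1$-bounded, and that $|\Lambda_\cR(f)|>e^{-\lambda k}$. Then there exist $S\subseteq\cR$ with $\#S\le\tau k$, a positive integer $r\le e^{O(k)}$, and polynomials $P_p\in\cV$ for $p\in\cR\setminus S$, such that
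\begin{equation}\label{eq:arc}
\|rq_S^s\theta_j(\ma{P})\|\le N^{1/2-j}\qquad(1\le j\le s)
\end{equation}
and
\begin{equation}\label{eq:upper}
|\Lambda_\cR(f)|\le(9/\tau)^{\tau k}\prod_{p\in\cR\setminus S}\big(|\widehat{f_p}(P_p)|+\eta\big).
\end{equation}
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:dec} to each $f_p$, with a parameter that exceeds neither $\eta$ nor the constant given by Proposition \ref{pro:inv} for $\tau$ and $\lambda+3$. Let $M$ be a fixed bound for the sizes of the resulting sets $L_p$. On expanding the product we obtain
$$
\Lambda_\cR(f)=\sum_{S\subseteq\cR}\frac1N\sum_{n\le N}\prod_{p\in S}f_p^\flat(n)\prod_{p\in\cR\setminus S}f_p^\sharp(n).
$$
All the factors have modulus at most $3$. The sets with $\#S>\tau k$ therefore contribute at most $6^ke^{-(\lambda+3)k}\le e^{-(\lambda+1)k}$.

For the remaining sets we have $q_S^{2s}\le N^{1/4}$. Write $n=u+q_Sm$, with $1\le u\le q_S$. The factors $f_p^\flat$ do not depend on $m$. On expanding the $f_p^\sharp$, we see that the average over $m$ has modulus at most
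\begin{equation}\label{eq:expand}
3^{\tau k}\sum_{\ma{P}\in\prod L_p}\ \prod_{p\in\cR\setminus S}\big(|\widehat{f_p}(P_p)|+\eta\big)\,\big|\E_me(\gamma_1m+\cdots+\gamma_sm^s)\big|,
\end{equation}
where the $\gamma_l$ are the coefficients of $\sum_j\theta_j(\ma{P})(u+q_Sm)^j$. Put $\sigma=(12M)^{-k}e^{-(\lambda+1)k}$. The terms whose last factor is less than $\sigma$ contribute at most $e^{-(\lambda+1)k}$ to $\Lambda_\cR(f)$ in total. For the other terms, Lemma \ref{lem:weyl} gives $r\le e^{O(k)}$ with
\begin{equation}\label{eq:gamma}
\|r\gamma_l\|\le e^{O(k)}(q_S/N)^l\qquad(1\le l\le s).
\end{equation}

The substitution $x=u+q_Sm$ is invertible modulo each $p\notin S$. We may therefore apply Lemma \ref{lem:major} to each coefficient of the polynomials $P_p(u+q_Sm)$. This shows that \eqref{eq:gamma} holds for at most $e^{o(k)}$ of the families in \eqref{eq:expand}. Moreover
$$
q_S^s\theta_j(\ma{P})=\sum_{l\ge j}\binom lj(-u)^{l-j}q_S^{s-l}\gamma_l.
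$$
Hence \eqref{eq:gamma} implies $\|rq_S^s\theta_j(\ma{P})\|\le e^{O(k)}q_S^{2s}N^{-j}$, which gives \eqref{eq:arc}. Finally there are at most $(e/\tau)^{\tau k}$ sets $S$, and $3e<9$. We obtain \eqref{eq:upper} on taking the largest of the surviving products.
\end{proof}

\section{Products of periodic functions: van der Corput differencing}\label{s:vdc}

In this section we prove Proposition \ref{pro:inv}. We may suppose that $\tau\le\ve/9$ and $\lambda\ge1$. If $\#\cR\le2b$ then $q_\cR\le N^{1/2}$, and so
$$
\Lambda_\cR(f)=\prod_{p\in\cR}\widehat{f_p}(0)+O(N^{-1/2}).
$$
This proves the proposition for such $\cR$, and in particular for $s=1$.

We now assume the proposition for $s$, and take $\cV$ and $G_p$ to be defined with this value of $s$. Let $2b<\#\cR\le(s+1)b$, and suppose that $|\Lambda_\cR(f)|>e^{-\lambda k}$. Let $\mathcal{U}\subseteq\cR$ be any set of $\lfloor\tau k\rfloor+1\le b$ primes. It will suffice to show that
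\begin{equation}\label{eq:want}
\|f_p\|_{s+1}\gg1\quad\text{for some }p\in\mathcal{U}.
\end{equation}

Choose $B\subseteq\cR\setminus\mathcal{U}$ with $b$ elements, and put $T=\lfloor N^{1/2}\rfloor$. For $h\le T$, the shift $n\mapsto n+q_Bh$ changes $\Lambda_\cR(f)$ by $O(N^{-1/4})$, and it does not affect the factors with $p\in B$. Averaging over $h$ and applying Cauchy's inequality, we find that
$$
|\Lambda_\cR(f)|^2\ll N^{-1/4}+\frac1T\sum_{h=1}^T|\Lambda_{\cR\setminus B}(\Delta_{q_Bh}f)|.
$$
Thus at least $e^{-3\lambda k}T$ of the terms in the sum exceed $e^{-3\lambda k}$.

To each such term we apply Lemma \ref{lem:struct}, with $3\lambda$ in place of $\lambda$ and with $\tau_1=\min\{\tau/6,\ve/(16s)\}$ in place of $\tau$. We take $\eta$ so small that $18(2\eta)^{\tau_1}<e^{-3\lambda}$. The lemma produces $S$, $r$ and $\ma{P}$, depending on $h$. Since $(9/\tau_1)^{\tau_1}\le9$, it follows from \eqref{eq:upper} that
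$$
g_p(h):=(q_Bh,P_p)\in\Gamma(f_p,\eta)
$$
for all but at most $\tau_1k$ primes $p\in\cR\setminus(B\cup S)$.

Cover each $\Gamma(f_p,\eta)$ as in Lemma \ref{lem:cover}. Say that $p$ is exceptional for $h$ if $q_Bh$ is the first coordinate of an element that is not covered. By the Chinese remainder theorem, the number of $h\le T$ with $\tau_1k$ or more exceptional primes is at most $2^{k+1}\xi^{\tau_1k}T$. We fix $\xi$ so that this is at most $\frac12e^{-3\lambda k}T$, and discard these $h$. For each remaining $h$, the element $g_p(h)$ lies in one of the covering sets for all $p\in\cR\setminus(B\cup S)$, apart from a set $S'$ of at most $2\tau_1k$ primes.

There are only $e^{O(k)}$ possibilities for $S$, $S'$, $r$ and the choice of covering sets. We may therefore pass to a set $\cT$ of values of $h$, with $\#\cT\ge e^{-O(k)}T$, on which all of these are constant. Put
$$
\cR^*=\cR\setminus(B\cup S\cup S'),\qquad\mathcal{U}^*=\mathcal{U}\cap\cR^*,\qquad d=q_S^sq_{S'}.
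$$
Then $\#\mathcal{U}^*\ge\tau k/2$. For $h\in\cT$ we have an element
$$
g(h):=(g_p(h))_{p\in\cR^*}\in\prod_{p\in\cR^*}x_pW_p,
$$
where the $W_p$ have the properties in Lemma \ref{lem:cover}. From now on $\ma{P}$ denotes a family indexed by $\cR^*$. Since $q_{S'}\le N^{1/4}$, we deduce from \eqref{eq:arc} that the polynomial part $\ma{P}$ of $g(h)$ satisfies
\begin{equation}\label{eq:flat}
\|rd\,\theta_j(\ma{P})\|\ll N^{3/4-j}\qquad(1\le j\le s).
\end{equation}

We proceed to measure the growth of these elements under multiplication. Choose $h_0\in\cT$, let $h_1,h_2,\dots$ be independent and uniform on $\cT$, and put
$$
Y^{(m)}:=\prod_{i=1}^mg(h_0)^{-1}g(h_i)\in\prod_{p\in\cR^*}W_p^{2m}.
$$
The first coordinates of $Y^{(m)}$ are the residues of the integer $q_B\sum_i(h_i-h_0)$. For $J\subseteq\cR^*$, the probability that $h_1$ lies in a given class modulo $q_J$ is at most $e^{O(k)}/\min\{T,q_J\}$. Hence there is a fixed $\lambda_1$, independent of $m$, such that
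\begin{equation}\label{eq:low}
\HH\big((Y_p^{(m)})_{p\in J}\big)\ge\log\min\{T,q_J\}-\lambda_1k.
\end{equation}

For an upper bound, fix $m$. Property \eqref{eq:flat} is preserved, with a new implied constant, under addition, under negation, and under the substitution $x\mapsto x+t$ for any integer $t\ll N$. By \eqref{eq:law} it therefore holds for the polynomial part of $Y^{(m)}$. Once the first coordinates are given, Lemma \ref{lem:cover}(i) confines each $P_p$ to a set of $O(1)$ polynomials. Since $d$ is coprime to $q_{\cR^*}$, Lemma \ref{lem:major} leaves at most $e^{o(k)}$ possibilities for $\ma{P}$. Thus
\begin{equation}\label{eq:up}
\HH(Y^{(m)})\le\log\min\{T,q_{\cR^*}\}+o(k).
\end{equation}

Let $\zeta=10^{-7}\tau$. On comparing \eqref{eq:low} and \eqref{eq:up}, we find $m=2^i$, with $i\le1+(\lambda_1+1)/\zeta$, such that $\HH(Y^{(2m)})\le\HH(Y^{(m)})+\zeta k$. In other words
\begin{equation}\label{eq:slow}
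\HH(YY')\le\HH(Y)+\zeta k,
\end{equation}
where $Y,Y'$ are independent copies of $Y^{(m)}$, and $m\ll1$.

We now localise \eqref{eq:slow} to a single prime by the chain rule, much as in the fibring argument of Gowers, Green, Manners and Tao \cite{GGMT}. Order $\cR^*$ so that $\mathcal{U}^*$ comes first, and write $Y_{<p}$ for the components of $Y$ that precede $p$. Given the values of $Y_{<p}$ and $Y'_{<p}$, let $U_p$ and $V_p$ be independent variables with the conditional laws of $Y_p$ and $Y_p'$. Put
$$
D_p:=2\HH(U_pV_p)-\HH(U_p)-\HH(V_p)\ge0,
$$
which is a function of these values. Since
$$
\HH(YY')\ge\sum_{p\in\cR^*}\HH(Y_pY_p'\mid Y_{<p},Y'_{<p}),
$$
it follows from \eqref{eq:slow} that $\sum_p\E D_p\le2\zeta k$.

Let $\varpi_p$ be the probability, over $Y_{<p}$, that $U_p$ has an atom of mass at least $9/10$. As $\#W_p^{2m}\ll p$, we always have $\HH(U_p)\le\log p+O(1)$. If there is such an atom then $\HH(U_p)\le\frac1{10}\log p+O(1)$. Taking $J=\mathcal{U}^*$ in \eqref{eq:low}, for which $q_J\le T$, we obtain
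$$
\sum_{p\in\mathcal{U}^*}\varpi_p\log p\ll k.
$$
Consequently
$$
\sum_{p\in\mathcal{U}^*}\big(\varpi_p+10^6\,\E D_p\big)\le o(k)+\tau k/5<\#\mathcal{U}^*.
$$
There is therefore a prime $p\in\mathcal{U}^*$, and a choice of $Y_{<p}$ and $Y'_{<p}$, for which $D_p\le10^{-6}$ and $U_p$ has no atom of mass $9/10$ or more. By Lemma \ref{lem:ent}, the set $W_p^{4m}$ contains a non-trivial subgroup. Lemma \ref{lem:cover}(ii) now yields \eqref{eq:want}, and this establishes Proposition \ref{pro:inv}.

\section{The asymptotic formula}\label{s:end}

Recall the constants in \eqref{eq:c}. Put $g_p=\delta_p^{-1}1_{A_p}-1$, so that $g_p$ has mean zero and $|g_p|\le1/\delta$. We consider the polynomial
$$
\Phi(z):=\frac1N\sum_{n\le N}\prod_{p\in\cP}\big(1+zg_p(n)\big)=1+\sum_{j=1}^kc_jz^j.
$$
Since $Z(I)=\Phi(1)N\prod\delta_p$, our task is to show that $|\Phi(1)-1|\le e^{-ck}$.

\begin{lem}\label{lem:circle}
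We have $|\Phi(z)|\le e^{o(k)}$ uniformly for $|z|=R$.
\end{lem}

\begin{proof}
Take $s=\lceil9/\ve\rceil$, so that $k\le sb$, and let $0\ne P\in\cV$. By \eqref{eq:weil}, applied to the multiples of $P$, the values $P(x)/p$ are asymptotically equidistributed modulo $1$, uniformly in $P$. Using the inequality
$$
\cos u\le\cos\pi\delta+\max\{0,\cos u-\cos\pi\delta\},
$$
we deduce that
$$
|\E_{x\in A_p}e_p(-P(x))|\le\cos\pi\delta+\frac1\delta\Big(\frac{\sin\pi\delta}{\pi}-\delta\cos\pi\delta\Big)+o(1)=\kappa+o(1).
$$
Since $R\kappa<1$, and $1+zg_p$ has mean $1$, it follows that $\|1+zg_p\|_s\le1$.

Put $w=1+R/\delta$. The functions $f_p=(1+zg_p)/w$ are $1$-bounded and have $\|f_p\|_s\le1/w$. Apply Lemma \ref{lem:struct} with $\cR=\cP$ and $\lambda=\log w$. We find that either $|\Phi(z)|\le1$, or
$$
|\Phi(z)|\le(9w/\tau)^{\tau k}(1+\eta w)^k.
$$
The lemma follows, since $\tau$ and $\eta$ may be taken arbitrarily small.
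\end{proof}

The coefficient $c_j$ is the sum of the $\Lambda_S(g)$ over the $j$-element subsets $S\subseteq\cP$. If $1\le j\le b$, the product $\prod_{p\in S}g_p$ has mean zero and period $q_S\le N^{1/4}$. Hence
$$
\sum_{1\le j\le b}|c_j|\le(2/\delta)^kN^{-3/4}.
$$
For $j>b$, Lemma \ref{lem:circle} and Cauchy's inequality give $|c_j|\le e^{o(k)}R^{-j}$. We conclude that
$$
|\Phi(1)-1|\le(2/\delta)^kN^{-3/4}+e^{o(k)}R^{-\ve k/8}\le e^{-ck}.
$$
Thus \eqref{eq:asym} holds for all sufficiently late terms of our sequence of counterexamples. This contradiction proves Theorem \ref{crit}(i). In view of Proposition \ref{pro:reg}, it also completes the proof of Theorem \ref{main}.

\begin{thebibliography}{99}

\bibitem{BDIR} F. Benhamouda, A. Degwekar, Y. Ishai and T. Rabin, On the local leakage resilience of linear secret sharing schemes. \emph{J. Cryptology} \textbf{34} (2021), article 10.

\bibitem{BGM} J. Brakensiek, S. Gopi and V. Makam, Generic Reed--Solomon codes achieve list-decoding capacity. \emph{Proc. 55th ACM Symposium on Theory of Computing}, 2023.

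\bibitem{Fou} J.J.F. Fournier, Sharpness in Young's inequality for convolution. \emph{Pacific J. Math.} \textbf{72} (1977), 383--397.

\bibitem{Gal} P.X. Gallagher, A larger sieve. \emph{Acta Arith.} \textbf{18} (1971), 77--81.

\bibitem{Gow} W.T. Gowers, A new proof of Szemer\'edi's theorem for arithmetic progressions of length four. \emph{Geom. Funct. Anal.} \textbf{8} (1998), 529--551.

\bibitem{GGMT} W.T. Gowers, B. Green, F. Manners and T. Tao, On a conjecture of Marton. \emph{Ann. of Math.} \textbf{201} (2025), 515--549.

\bibitem{GR} S.W. Graham and C.J. Ringrose, Lower bounds for least quadratic non-residues. \emph{Analytic number theory (Allerton Park, 1989)}, 269--309, Birkh\"auser, 1990.

\bibitem{GK} A. Granville and P. Kurlberg, Poisson statistics via the Chinese remainder theorem. \emph{Adv. Math.} \textbf{218} (2008), 2013--2042.

\bibitem{GT} B. Green and T. Tao, The quantitative behaviour of polynomial orbits on nilmanifolds. \emph{Ann. of Math.} \textbf{175} (2012), 465--540.

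\bibitem{GSS} V. Guruswami, A. Sahai and M. Sudan, ``Soft-decision'' decoding of Chinese remainder codes. \emph{Proc. 41st IEEE Symposium on Foundations of Computer Science}, 2000.

\bibitem{HB} D.R. Heath-Brown, Hybrid bounds for Dirichlet $L$-functions. \emph{Invent. Math.} \textbf{47} (1978), 149--170.

\bibitem{KS} E. Kowalski and K. Soundararajan, Equidistribution from the Chinese remainder theorem. \emph{Adv. Math.} \textbf{385} (2021), article 107776.

\bibitem{MPSW} H.K. Maji, A. Paskin-Cherniavsky, T. Suad and M. Wang, Constructing locally leakage-resilient linear secret-sharing schemes. \emph{Advances in Cryptology -- CRYPTO 2021}, Springer, 2021.

\bibitem{Tao} T. Tao, Product set estimates for non-commutative groups. \emph{Combinatorica} \textbf{28} (2008), 547--594.

\bibitem{Tao2} T. Tao, Sumset and inverse sumset theory for Shannon entropy. \emph{Combin. Probab. Comput.} \textbf{19} (2010), 603--639.

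\bibitem{TTV} L. Trevisan, M. Tulsiani and S. Vadhan, Regularity, boosting, and efficiently simulating every high-entropy distribution. \emph{Proc. 24th IEEE Conference on Computational Complexity}, 2009.

\end{thebibliography}
\end{document}
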